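\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\title[Torsion fibres of ramified covers]{Torsion fibres of ramified covers of semiabelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[subsection]
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{proposition}[theorem]{Proposition}
 \newtheorem{corollary}[theorem]{Corollary}
 \newtheorem{maintheorem}{Theorem}
 \renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
 \newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
 \newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
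\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
 We show that lifting a general torsion point of order $N$ on a semiabelian variety to a cover of log general type produces a field whose Galois closure has degree at least $\exp(c(\log N)^{3/2})$. We deduce a Hilbert irreducibility theorem at the torsion points of any semiabelian variety, valid over the field cut out by the \'etale cohomology of any variety. A special case is a conjecture of Zannier.
\end{abstract}

\maketitle

\section*{Introduction}

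Let $G \ne 0$ be a semiabelian variety over a number field $K$, and let $\pi: Y \to G$ be a \emph{cover}: a finite surjective morphism with $Y$ normal and geometrically irreducible. If $\pi$ is \'etale, then over $\Kb$ it is an isogeny, and the points above torsion points are again torsion. If $\pi$ is ramified, one expects these points to generate fields which look nothing like torsion fields.

For tori this was proved by Dvornicich and Zannier \cite{DZ}, \cite[Theorem 2.1]{Zan}: the torsion points which lift to a ramified cover over $K(\mu_\infty)$ are not Zariski dense. Their proof rests on Loxton's theorem on sums of roots of unity. Zannier \cite[\S 2]{Zan} conjectured the same statement for an abelian variety $A$ and the field $K(A_{\mathrm{tors}})$. The closest published results we know of are the weak Hilbert property for abelian varieties with dense rational points, due to Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}, and its extension by Bary-Soroker, Fehm and Petersen \cite{BFP} to elliptic curves over $\QQ$ viewed over torsion fields. Both rely on points of infinite order.

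In this paper we treat all semiabelian varieties, split or not, and we measure how large the fields in question are.

\begin{maintheorem}\label{thm:A}
 Suppose that the branch locus of $\pi$ has finite stabilizer in $G$. Then there are $c > 0$ and a proper closed subset $Z \subset G$ with the following property. If $x \notin Z$ is a torsion point of order $N$ and $\pi(y) = x$, then the Galois closure of $K(y)/K$ has degree at least $\exp\left(c (\log N)^{3/2}\right)$.
\end{maintheorem}

We have not found a superpolynomial bound of this kind in the literature even for $G = \Gm$. It allows us to replace the torsion field by much larger fields. For a separated $K$-scheme $X$ of finite type, let $K_X$ be the extension of $K$ cut out by the representations $H^*(X_{\Kb}, \QQ_\ell)$ for all $\ell$. For suitable $X$ this field contains the torsion of $G$, all roots of finitely many given numbers, and the field cut out by the adelic representation of a given newform.

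\begin{maintheorem}\label{thm:B}
 If $\pi$ is ramified, then for any $X$ the torsion points in $\pi\left(Y(K_X \Kab)\right)$ lie in a finite union of torsion translates of proper semiabelian subvarieties.
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
 If $\pi$ has no nontrivial \'etale subcover over $\Kb$, then $\pi^{-1}(x)$ is irreducible over $K_X \Kab(x)$ for all torsion points $x$ outside such a finite union.
\end{maintheorem}

Taking $X = G$ in Theorem \ref{thm:B} gives the theorem of Dvornicich--Zannier when $G$ is a torus, and Zannier's conjecture when $G$ is an abelian variety.

In \S\ref{sect:images} we collect facts about adelic Galois images. The independence of $\ell$-adic representations shows that a lift defined over $K_X\Kab$ has a Galois closure of degree polynomial in $N$. It also supplies a substitute for homotheties, which are not available on a general semiabelian variety. In \S\ref{sect:diff} we use Fontaine's differentials \cite{Fon} to show that a torsion point is highly ramified in every direction of a suitable subgroup; Kummer theory makes up for the failure of Poincar\'e reducibility. In \S\ref{sect:main} we prove Theorem \ref{thm:A}: the conjugates of $y$ give many independent algebraic functions, and a combination of these has a leading Taylor coefficient which contradicts the product formula. Theorems \ref{thm:B} and \ref{thm:C} are deduced in \S\ref{sect:hilbert}.

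Several ideas are borrowed. Playing Galois conjugation against multiplication maps goes back to Lang. Lifting points to $p$-adic thickenings in order to differentiate them follows Fontaine and Colmez \cite{Col}. Making many functions out of one, so as to violate a dimension bound, is in the spirit of Calegari--Dimitrov--Tang \cite{CDT}. The last step is Bost's slope method \cite[\S 4]{Bost}.

\section{Adelic Galois images}\label{sect:images}

We write $\Gamma_K = \Gal(\Kb/K)$, and $\TT(G) = \prod_\ell T_\ell(G)$. From now on $c \ge 2$ denotes a sufficiently divisible integer depending only on the fixed varieties; it may be enlarged finitely many times.

\subsection{Independence and Galois closures}

Choose stable lattices in the spaces $H^*(X_{\Kb}, \QQ_\ell)$, giving representations $\rho_\ell: \Gamma_K \to \GL_n(\ZZ_\ell)$.

\begin{theorem}[{Serre \cite[Th\'eor\`eme 1 and \S 3.2]{Ser}}]\label{thm:serre}
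 After a finite extension of $K$, the $\rho_\ell$ are independent: the image of $\rho = \prod_\ell \rho_\ell$ is the product of their images.
\end{theorem}

\begin{proposition}\label{prop:closure}
 Suppose the $\rho_\ell$ are independent, and let $K_N$ be the field cut out by $\rho \bmod N$. If $K' \subset K_X\Kab$ has degree at most $d$ over $K_N$, then the Galois closure of $K'/K$ has degree $O_{n,d}(N^{n^2})$.
\end{proposition}

\begin{proof}
 We may assume $K'/K_N$ is Galois, of degree at most $d!$. Let $\Delta' \subset \Delta \subset \Gamma$ be the Galois groups of $K_X\Kab$ over $K'$, $K_N$ and $K$. Then $\Gamma$ embeds in $\rho(\Gamma_K) \times \Gal(\Kab/K)$. Let $\Sigma \subset \Gamma$ be the common kernel of the $\rho_\ell$ with $\ell \nmid N$. By independence $\Gamma = \Sigma\Delta$, so it suffices to bound the index of $\bigcap_{\sigma \in \Sigma} \sigma\Delta'\sigma^{-1}$ in $\Delta$.

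 Every closed subgroup of $U = \prod_{\ell \mid N}(1 + \ell M_n(\ZZ_\ell))$ has $O_n(1)$ generators, and so has boundedly many open subgroups of any given index. The normal subgroup $U' = \Sigma \cap \Delta \cap \Gal(K_X\Kab/\Kab)$ of $\Gamma$ embeds in $U$. Hence $U' \cap \Delta'$ contains a subgroup $U''$ which is normal in $\Gamma$ and has bounded index in $U'$.

 Since $[\Sigma, \Delta] \subset U'$, for each $\sigma \in \Sigma$ the group $\Delta_\sigma = \{h \in \Delta : [\sigma, h] \in U''\}$ has bounded index in $\Delta$. It contains the kernel of $\Delta \to U$, so only boundedly many groups $\Delta_\sigma$ occur. Their intersection with $\Delta'$ lies in every $\sigma\Delta'\sigma^{-1}$.
\end{proof}

\subsection{Weight elements}\label{sect:weight}

Write $G$ as an extension of an abelian variety $A$ by a torus $S$. After a finite extension of $K$ we may assume that $S$ is split, that all endomorphisms of $A$ are defined over $K$, that the $\ell$-adic monodromy groups of $A$ are connected, and that the Tate modules of $G \times \Gm$ are independent. These assumptions stay in force until \S\ref{sect:hilbert}.

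\begin{lemma}\label{lemma:weight}
 Every torsion point $x \in G$ of order $N$ can be written $x = x' + x''$, with $x' \in G[cN]$ and $x'' \in S[cN]$, so that the following holds. If $a$ is the $c$-th power of an integer prime to $N$, then $\sigma_a x = ax' + a^2x''$ for some $\sigma_a \in \Gamma_K$.
\end{lemma}

\begin{proof}
 Let $\Gamma_\ell$ be the Galois image on $T_\ell G$, and $U_\ell \subset \Hom(T_\ell A, T_\ell S)$ the subgroup acting trivially on $A$ and $S$. By Serre's theorem on homotheties \cite[Th\'eor\`eme 3]{Win} and the Weil pairing, for every $\ell$ and every $c$-th power $a \in \ZZ_\ell^\times$ some $\gamma \in \Gamma_\ell$ acts as $a$ on $A$ and as $a^2$ on $S$. (This is clear if $A = 0$.)

 Fix one such element $\gamma_0$, with $a_0 \ne 1$, and with $a_0 \not\equiv 1 \bmod \ell$ if $\ell$ is large. Its eigenspaces give a splitting $V_\ell G = V' \oplus V_\ell S$, whose projectors have denominator $a_0 - 1$. Let $w(a)$ act on the summands by $a$ and $a^2$. Any $\gamma$ as above is $w(a)(1 + u)$ with $u \in \Hom(V', V_\ell S)$, and taking the commutator with $\gamma_0$ gives $(a_0 - 1)u \in U_\ell$. So $w(a) \in \Gamma_\ell$ for all $c$-th powers $a$ if $\ell$ is large, and for $a$ in a subgroup of finite index otherwise. Enlarge $c$, decompose $x$ using the splittings, and apply independence.
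\end{proof}

\subsection{Elements satisfying a fixed polynomial}

\begin{lemma}\label{lemma:poly}
 There is a monic $P \in \ZZ[X]$, with $P(0) \ne 0$ and with no ratio of distinct roots a root of unity, such that the following holds. Let $\Gamma_0$ be the closed subgroup generated by all $\sigma \in \Gamma_K$ with $P(\sigma) = 0$ on $\TT(A \times \Gm)$. Then for every torsion point $(y, \zeta)$ of $A \times \Gm^r$, the group generated by its $\Gamma_0$-orbit contains $(0, c\zeta)$ and all Galois conjugates of $(cy, 0)$.
\end{lemma}

\begin{proof}
 By a theorem of Serre \cite[Corollary 3.8]{Chi} there are good places $v_1, v_2$, of residue characteristics $p_1 \ne p_2$, such that the Frobenius $\pi_i$ at $v_i$ generates a dense subgroup of a maximal torus of the $\ell$-adic monodromy group of $A$, for all $\ell \ne p_i$. Let $P$ be the product of $X - 1$, the $X - \mathrm{N}v_i$, and the minimal polynomials of the $\pi_i$. The condition on its roots holds, by absolute values and because the tori are connected.

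 By independence, some element of $\Gamma_K$ acts on $\TT(A \times \Gm)$ as Frobenius at $v_i$ away from $p_i$, and trivially at $p_i$. It lies in the normal subgroup $\Gamma_0$. Hence the $\hat\ZZ$-algebra generated by $\Gamma_0$ contains $c$ times the projectors onto $\TT(A)$ and $\TT(\Gm)$. It remains to compare the subalgebras $R_0 \subset R$ of $\End T_\ell A$ generated by $\Gamma_0$ and $\Gamma_K$. For every $\ell$ the index is finite, since the conjugates of a maximal torus are dense. We show that $R_0 = R$ for large $\ell$.

 For large $\ell$, the algebra $R$ is the commutant of $\End A$ \cite[Ch.~IV]{FW}, so it is saturated and we may work modulo $\ell$. The closure of the monodromy group over $\ZZ_\ell$ is reductive, and the Galois image has bounded index in its $\ZZ_\ell$-points (\cite{Win}; see \cite[Theorem 1.2]{Zyw}). Let $\mathbb{G}$ be its special fibre. The Galois image then contains the group $\mathbb{G}(\FF_\ell)^+$ generated by the elements of order $\ell$, which is a central product of quasi-simple normal subgroups. The torus generated by $\pi_1$ reduces to a maximal torus $\mathbb{T}$ of $\mathbb{G}$ lying in the \'etale algebra $\FF_\ell[\pi_1]$. As $\mathbb{T}$ is its own centralizer, $\pi_1$ centralizes none of the quasi-simple factors, so the image of $\Gamma_0$ contains them all. Finally $\mathbb{G}(\FF_\ell) = \mathbb{T}(\FF_\ell)\mathbb{G}(\FF_\ell)^+$, and $\mathbb{T}(\FF_\ell)$ lies in the image of $R_0$.
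\end{proof}

\subsection{Kummer theory}\label{sect:kummer}

The extension $G$ is given by a homomorphism from the characters of $S$ to $A^\vee(K)$. Take the $\End(A)$-module generated by its image, and multiply by a positive integer to make it torsion-free. The resulting lattice in $A^\vee(K)$ defines an extension $G_1$ of $A$ by a split torus $S_1$. By construction $\End(A)$ acts on $G_1$, and there is a homomorphism $G_1 \to G$ lying over multiplication by a positive integer on $A$. In particular $G_1 \times S \to G$ is surjective.

\begin{lemma}\label{lemma:kummer}
 The elements $(\sigma - 1)t$, with $t \in \TT(G_1)$ and $\sigma$ acting trivially on $\TT(A \times \Gm)$, topologically generate a subgroup of finite index in $\TT(S_1)$.
\end{lemma}

\begin{proof}
 Let $Q_1, \dots, Q_r$ be a basis of the lattice, and let $C \subset (A^\vee)^r$ be the identity component of the closure of $\ZZ \cdot (Q_1, \dots, Q_r)$. The image of the adelic Kummer map of this point is commensurable with $\TT(C)$ (\cite{Rib}; see \cite[Theorem 5.2]{Ber}), and $\sigma - 1$ is obtained from it by the Weil pairing. As the $Q_j$ are independent, $\ZZ^r \to \Hom(C, A^\vee)$ is injective. So no nonzero element of $\ZZ_\ell^r$ kills $T_\ell C$, and for large $\ell$ no nonzero element of $\FF_\ell^r$ kills $C[\ell]$. This is the dual of the assertion.
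\end{proof}

\section{Differentials of torsion points}\label{sect:diff}

Put $H = G_1 \times S \times S$, let $S^* = S_1 \times S \times S$ be its maximal torus, and put $H^* = G_1 \times S^*$. Only these groups, $G$, and their factors, tori and abelian quotients will occur. Fix $K$-bases of their Lie algebras, and give the spaces $\omega$ of invariant forms the dual bases.

Let $\cL$ be the cube of a symmetric ample line bundle on $A$, rigidified at $0$, with its canonical metrics. The identifications $[b]^*\cL = \cL^{b^2}$ are isometries, and torsion points have height zero. We fix projective $\cO_K$-models of compactifications of our groups, mapping to a model of $(A, \cL)$, and we write $\cL$ for the pullbacks as well. All primes of bad reduction for these data divide $c$. Sums $\sum_w$ over places carry the usual weights, so that they do not depend on the number field used.

\subsection{Lifts}

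Let $L/K$ be a finite Galois extension and $w \mid v$ finite places. Let $W \subset \cO$ be the integers of the completed maximal unramified extensions of $K_v$ and $L_w$, and $F = \operatorname{Frac}\cO$. Choose a uniformizer $\varpi$ of $L_w$, with Eisenstein polynomial $E \in W[u]$. Embed $W[[u]]$ in $F[[s]]$ by $u \mapsto \varpi + s$. For $J \ge 0$ put
\[ z_J = E(u)/u^J, \qquad R_J = \Big\{ \sum_{i \ge 0} g_i z_J^i : g_i \in W[[u]] \Big\} \subset F[[s]]. \]
These rings increase with $J$; each is $z_J$-adically complete, and $R_J/z_JR_J = \cO$. Two facts follow at once.
\begin{enumerate}
 \item[(R1)] If $b \in R_J$ is divisible by $s^j$, its coefficient of $s^j$ lies in $(E'(\varpi)\varpi^{-J})^j\cO$.
 \item[(R2)] If $b \in R_J$ and $b(0) \in \varpi^j\cO$, then $b/u^j \in R_{J+j}$. This quotient is a unit if $\ord_\varpi b(0) = j$.
\end{enumerate}

\begin{definition}
 A \emph{lift of level $J$} of an $L$-rational torsion point $y$ is an $R_J$-point $\tilde y$ of the model with $\tilde y(0) = y$. We write $\tau(\tilde y)$ for a generator of the pullback of $\cL$ to $R_J$.
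\end{definition}

Lifts are $F[[s]]$-points of the group, so they can be added. Lifts of $0$ lie in the formal group, which is uniquely divisible. Put $\nu = \ord_\varpi c$. The constants below do not depend on $L$ or $w$.

\begin{lemma}\label{lemma:lifts}\mbox{}
 \begin{enumerate}
  \item Every $y$ has a lift of level $O(\nu)$ whose tangent vector $\tilde y'(0)$ is defined over $L_w$.
  \item Sums and differences of lifts of level $J$, and their images under a fixed homomorphism, have level $J + O(\nu)$.
  \item A fixed section of $\cL^D$ over the group takes a value in $u^{-O(\nu)}R_{J + O(\nu)}\,\tau(\tilde y)^D$ on a lift of level $J$. For $b \ge 1$ the lift $b\tilde y$ has level $J' = J + O(\nu\log 2b)$, and $\tau(b\tilde y) \in u^{\ZZ}R_{J'}^\times\,\tau(\tilde y)^{b^2}$.
  \item In suitable formal coordinates, lifts of $0$ of level $J$ have coordinates in $z_{J'}R_{J'}$ with $J' = J + O(\nu)$, and points with coordinates in $z_JR_J$ are lifts of level $J + O(\nu)$. Dividing a lift of $0$ by an integer $m$ raises its level by $O(\nu + \ord_\varpi m)$.
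 \end{enumerate}
\end{lemma}

\begin{proof}
 The torsion points form a bounded set at each $v$, and are integral if $v \nmid c$. So a fixed ideal sheaf on a model which is trivial on the group itself has order $j = O(\nu)$ at every torsion point. By (R2) it pulls back to the principal ideal $(u^j)$ in $R_{J+j}$.

 Applied to base ideals of rational maps, this gives (2). Applied to the ideals which compare two models of a line bundle, it gives the first part of (3), and it shows that a fixed isomorphism of line bundles matches generators up to $u^{\ZZ}R_{J + O(\nu)}^\times$. For the rest of (3), use the isomorphism $(y_1 + y_2)^*\cL \otimes (y_1 - y_2)^*\cL = \cL^2 \boxtimes \cL^2$. It passes from the multiples $k, k+1$ to $2k, 2k+1, 2k+2$, and so reaches $b$ in $O(\log 2b)$ steps.

 For (1), choose local equations at $y$ with a Jacobian minor of order $j = O(\nu)$, and lift the coordinates of $y$ to polynomials in $u$. The equations then hold modulo $E$, so Newton's method converges in $R_{2j}$. This can be done over the unramified part of $L_w$.

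 For (4), scale algebraic local parameters by an integer so that the group law and the affine coordinates have integral expansions. The first two claims then follow from (R2). The inverse of $[m]$ has the form $t \mapsto m\,g(t/m^2)$ with $g$ integral, which gives the third.
\end{proof}

\subsection{The differential}

Suppose the $N$-torsion of our groups is defined over $L$. For an $N$-torsion point $y$ choose a lift as in Lemma \ref{lemma:lifts}(1), and put
\[ \xi_w(y) = \tilde y'(0)/E'(\varpi) \in \Lie \otimes L_w. \]
By parts (2) and (4) of the lemma, $\xi_w$ is well defined modulo $c^{-1}\Lie(\cO)$ after enlarging $c$. Modulo this lattice it is additive and commutes with all homomorphisms over $K$; for the latter it suffices to check a finite set of generators. A change of uniformizer comes from an automorphism of $W[[u]]$, and multiplies $\xi_w$ by a unit. Up to such units, $\xi_w$ is therefore Galois-equivariant.

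\begin{lemma}\label{lemma:fontaine}
 Let $C$ be $A$ or one of our tori. Let $\beta \in \End(C) \otimes \QQ$, and suppose the image of $\beta\TT(C)$ in $C_{\mathrm{tors}}$ lies in $M \subset C[N]$. Then for $w \mid p$ and $\eta \in \omega_C \otimes \Kb$,
 \[ |\beta^*\eta|_w \le c_p \max\Big(|\eta|_w, \ \max_{y \in M}|\eta(\xi_w(y))|_w\Big), \]
 where $c_p$ depends only on $p$ and equals $p^{1/(p-1)}$ for large $p$.
\end{lemma}

\begin{proof}
 Let $\Omega$ be the module of differentials of $\overline{\cO}$ over $W$. For $\eta$ in a suitable lattice, $y \mapsto y^*\eta$ is a homomorphism from torsion points to $\Omega$. This defines Fontaine's pairing $\langle \eta, t\rangle \in V_p\Omega$ for $t \in V_pC$ \cite{Fon}. Norm the line $V_p\Omega$ so that $T_p\Omega$ is its unit ball. In local coordinates we have $y^*\eta = \eta(\tilde y'(0))\,d\varpi$ for $\eta$ divisible by $c$, and $E'(\varpi)\,d\varpi = 0$. So if $t \in V_pC$ maps to $y$, then $|\langle \eta, t\rangle| \le |c|_w^{-1}\max(|\eta|_w, |\eta(\xi_w(y))|_w)$.

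 Since $\langle \beta^*\eta, t\rangle = \langle \eta, \beta t\rangle$, it remains to see that $|\eta|_w \le c_p\max_{t \in T_pC}|\langle\eta, t\rangle|$. For each $p$ some constant works, because $T_pC \otimes \mathbf{C}_p \to \Lie C \otimes \mathbf{C}_p(1)$ is the surjection in the Hodge--Tate decomposition \cite[Th\'eor\`eme 2]{Fon}. If $v$ is unramified, then $\iota = (\dlog\zeta_{p^n})_n$ has norm $p^{-1/(p-1)}$ \cite[Th\'eor\`eme 1]{Fon}, which settles the case of tori. At a good place for $A$, apply $\dlog$ to the Cartier pairing, as in \cite[\S 4]{Fon}. This gives
 \[ e(t, t')\,\iota = \langle \alpha(t'), t\rangle + \langle \alpha'(t), t'\rangle \qquad (t \in T_pA,\ t' \in T_pA^\vee), \]
 where $\alpha, \alpha'$ are the integral Hodge--Tate maps. So the square matrix of $t \mapsto (\langle \cdot, t\rangle, \alpha'(t))$ has inverse of norm at most $|\iota|^{-1}$, as required.
\end{proof}

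\subsection{Negligible relations}\label{sect:negligible}

From now on we consider a sequence of torsion points $z = z_i \in H$, of orders $N = N_i \to \infty$, and fields $L = L_i$ as above. We drop the index, and put $\Lambda = \log N$. Fix a non-principal ultrafilter on the indices. Limits and $o(\cdot)$ refer to it, and statements are asserted for almost all $i$ in its sense. A quantity is \emph{negligible} if it is $o(\Lambda)$, and a homomorphism is \emph{small} if its norm is $N^{o(1)}$.

\begin{lemma}\label{lemma:idempotent}
 Let $C$ be $A$ or $S^*$, and $y \in C[N]$. There are an idempotent $e \in \End(C) \otimes \QQ$, an integer $m = N^{o(1)}$ and a constant $\kappa > 0$ such that:
 \begin{enumerate}
  \item $me$ is a small endomorphism, and $(me)y = my$;
  \item $e$ is a linear combination of elements $\beta \in N^{-1}\End(C)$ with $\|\beta\| \le N^{-\kappa}$, for which the image of $\beta\TT(C)$ lies in the group $M$ generated by the Galois conjugates of $y$.
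 \end{enumerate}
\end{lemma}

\begin{proof}
 Let $\fa \subset \End(C)$ be the annihilator of $y$, and let $\fa_0$ be the $\QQ$-span of vectors realizing those successive minima of $\fa$ which are $N^{o(1)}$. Every small element of $\fa$ lies in $\fa_0$, so $\fa_0$ is a left ideal. By semisimplicity the linear conditions $1 - e \in \fa_0$ and $\fa_0e = 0$ are soluble. They force $e^2 = e$, and Cramer's rule gives a solution satisfying (1).

 Let $\fa^\vee$ be the dual of $\fa$ under the trace form. By Mahler's transference theorem, its vectors of norm at most $N^{-\kappa}$ span $\fa_0^\perp$ for some $\kappa > 0$, and $e \in \fa_0^\perp$. Since $\fa$ is a left ideal, every $\beta \in \fa^\vee$ satisfies $c\fa\beta \subset \End(C)$. Thus $cN\beta$ is an endomorphism, and the image of $c\beta\TT(C)$ is killed by $\fa$.

 For a torus, the points killed by $\fa$ are the multiples of $y$. For $C = A$, the finiteness of the $K$-isogeny class of $A$ \cite{FW, Zar} gives an isogeny $A/M \to A$ of bounded degree. The composite $A \to A/M \to A$ lies in $\fa$, so $c$ times any point killed by $\fa$ lies in $M$. Replacing each $\beta$ by $c^2\beta$ and decreasing $\kappa$ gives (2).
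\end{proof}

Write $z = (z_1, z_2) \in G_1 \times S^2$. Apply the lemma to the image of $z_1$ in $A$, obtaining $e$ and $m$. Then $\zeta = ((m - me)z_1, mz_2)$ lies in $S^*$. Apply the lemma to $\zeta$, obtaining $e'$ and $m'$. Put $m_0 = mm'$ and $z^* = (z_1, \zeta) \in H^*[N]$, and define
\[ \theta: H^* \to H, \qquad \theta(g, t) = m'(me)g + (m'e')t. \]
Then $\theta$ is small and $\theta(z^*) = m_0z$. Moreover $\theta^*\omega_H$ is contained in
\[ \omega_0 = e^*\omega_{G_1} \oplus e'^*\omega_{S^*} \subset \omega_{H^*}. \]

\subsection{Ramification in every direction}

For $\eta \in \omega_{H^*} \otimes \Kb$, put $\|\eta\|_w = \max(|\eta|_w, |\eta(\xi_w(z^*))|_w)$ if $w \mid N$, and $\|\eta\|_w = |\eta|_w$ otherwise. At infinite places we use hermitian norms.

\begin{theorem}\label{thm:isotropy}
 There is $\kappa > 0$ such that $\sum_w\log\|\eta\|_w \ge \kappa\Lambda$ for all nonzero $\eta \in \omega_0 \otimes \Kb$.
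\end{theorem}

\begin{proof}
 The sequences of algebraic numbers of negligible height form a subfield $\mathbb{F}$ of the ultrapower of $\Kb$. For $y_1, \dots, y_n \in H^*[N]$, let $\cZ(y_1, \dots, y_n)$ be the $\mathbb{F}$-vector space of those $(\eta_j) \in (\omega_{H^*} \otimes \mathbb{F})^n$ for which
 \[ \sum_{w \mid N}\log^+\Big|\sum_j\eta_j(\xi_w(y_j))\Big|_w \]
 is negligible. The ambiguity in $\xi_w$ does not affect this space, and $\sigma\cZ(y_1, \dots, y_n) = \cZ(\sigma y_1, \dots, \sigma y_n)$ for any sequence $\sigma$ in $\Gamma_K$. A subspace over $\mathbb{F}$ is represented by a sequence of subspaces over $\Kb$, and equalities can be checked on these.

 If the theorem fails, there is $\eta \in \cZ(z^*) \cap (\omega_0 \otimes \mathbb{F})$ with one coordinate equal to $1$.

 \emph{Step 1: $\cZ(z^*)$ is stable under $\Gamma_0$.} Suppose $P(\sigma) = 0$ on $\TT(A \times \Gm)$, with $P$ as in Lemma \ref{lemma:poly}. Then $P(\sigma)^2 = 0$ on $\TT(H^*)$. With $n = 2\deg P$, regard
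 \[ \cZ = \cZ(z^*, \sigma z^*, \dots, \sigma^{n-1}z^*) \]
 as a subspace of $\omega_{H^*} \otimes \mathbb{F}[X]/(P^2)$. Additivity of $\xi_w$ gives $X \cdot \sigma\cZ \subset \cZ$, with equality by dimension. For each index, some power $\sigma^k$ fixes the subspace representing $\cZ$, so that subspace is stable under $X^k$. By the condition on the roots of $P$, the element $X$ is a polynomial in $X^k$ modulo $P^2$. Hence $X\cZ = \cZ$, and so $\sigma\cZ = \cZ$. Intersecting with the first summand gives $\sigma\cZ(z^*) = \cZ(z^*)$.

 This holds for every such sequence $\sigma$. So for almost all indices the representing subspace is stable under all the generators of $\Gamma_0$ at once, and hence under $\Gamma_0$.

 \emph{Step 2.} Let $M_0$ be the group generated by $\Gamma_0z^*$. We claim that
 \begin{equation}\label{eq:span}
  \sum_{w \mid N}\max_{y \in M_0}\log^+|\eta(\xi_w(y))|_w = o(\Lambda).
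 \end{equation}
 By Step 1, $\sum_{w \mid N}\log^+|\eta(\xi_w(\sigma z^*))|_w$ is negligible uniformly in $\sigma \in \Gamma_0$. At $w \mid p$ only the $p$-part of $M_0$ matters. By Nakayama's lemma it is generated by the $p$-parts of at most $2\dim H^*$ points $\sigma_jz^*$, and so also by those of the $\sigma\sigma_jz^*$ for any $\sigma \in \Gamma_0$. Averaging over $\sigma$ bounds the maximum at $w$ by $2\dim H^*$ times the average over the orbit, plus $\log|\eta/c|_w$. This proves \eqref{eq:span}.

 \emph{Step 3.} Let $\beta$ be one of the elements which span $e$ in Lemma \ref{lemma:idempotent}. By Lemma \ref{lemma:poly}, the image of $M_0$ in $A$ contains the image of $c\beta\TT(A)$. The elements $\sigma$ of Lemma \ref{lemma:kummer} lie in $\Gamma_0$, and $\sigma - 1$ commutes with $\beta$. So $M_0$ contains the image of $c\beta\TT(S_1)$, after enlarging $c$.

 Now apply Lemma \ref{lemma:fontaine} to $\eta' = (c\beta)^*(\eta|_{S_1})$. Since $\sum_{p \mid N}\log c_p = o(\Lambda)$, and $\beta$ is integral away from $N$, equation \eqref{eq:span} gives $\sum_{w \nmid \infty}\log|\eta'|_w \le o(\Lambda)$. The infinite places contribute at most $-\kappa\Lambda + o(\Lambda)$. By the product formula $\eta' = 0$. Since $\eta \in \omega_0$, it follows that $\eta|_{S_1} = e^*(\eta|_{S_1}) = 0$.

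 Thus $\eta$ comes from $A \times S^*$, and \eqref{eq:span} holds for the image of $M_0$ there. By Lemma \ref{lemma:poly}, this image contains $c$ times the groups $M$ of Lemma \ref{lemma:idempotent}, in each factor separately. The same argument now gives $e^*(\eta|_A) = 0$ and $e'^*(\eta|_{S^*}) = 0$. So $\eta = 0$, a contradiction.
\end{proof}

For a form $\Psi$ on $\Lie H^*$, let $\|\Psi\|_w$ be its supremum on the unit ball dual to $\|\cdot\|_w$. For $w \mid N$ this ball is generated by $\xi_w(z^*)$ and the standard lattice.

\begin{corollary}\label{cor:forms}
 Every nonzero $\Psi \in \Sym^j\omega_0 \otimes L$ satisfies $\sum_w\log\|\Psi\|_w \ge j(\kappa\Lambda - O(1))$.
\end{corollary}

\begin{proof}
 By the absolute Siegel lemma \cite{RT}, the dual of $\omega_0$ has a basis $(b_k)$ over $\Kb$ whose heights have sum at most the height of $\bigwedge b_k$, plus $O(1)$. By Hadamard's inequality the heights of $b_k$ and of the dual vector $b_k^*$ then have sum at most $O(1)$. So $b_k$ has height at most $-\kappa\Lambda + O(1)$. Apply Cauchy's estimate and the product formula to a nonzero coefficient of $\Psi$ in this basis.
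\end{proof}

\section{Large Galois closures}\label{sect:main}

\subsection{Setup}

Let $\pi$ be as in Theorem \ref{thm:A}, of degree $d$. The theorem is unaffected by finite extensions of $K$, so we keep the assumptions of \S\ref{sect:weight}.

\begin{theorem}[Kawamata, Cadorel--Deng--Yamanoi]\label{thm:CDY}
 There is a proper closed subset of $Y$ containing the image of every nonconstant morphism from a semiabelian variety.
\end{theorem}

\begin{proof}
 By \cite[Theorem 27]{Kaw}, a cover of $G$ which is not of log general type is \'etale over the general translate of some nonzero semiabelian subvariety. That subvariety then stabilizes the branch divisor. So $Y$ is of log general type. For a smooth variety of log general type with a generically finite map to a semiabelian variety, it is proved in \cite{CDY} that the images of nonconstant maps from semiabelian varieties, regular outside codimension $2$, are not dense. Apply this to a resolution of $Y$.
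\end{proof}

Replacing $\cL$ by a power, choose a section $f$ of $\pi^*\cL$ which generates the function field of $Y$ over that of $G$. It satisfies a monic equation of degree $d$, whose coefficients $b_k$ are sections of $\cL^k$ over $G$. Let $\delta \ne 0$ be the discriminant of this equation.

Suppose Theorem \ref{thm:A} is false. Then there is a sequence of points $y \in Y(\Kb)$, eventually leaving every proper closed subset, such that $x = \pi(y)$ is torsion and the logarithm of the degree of the Galois closure is $o((\log \operatorname{order}(x))^{3/2})$. In particular no conjugate of $x$ is a zero of $\delta$, and no conjugate of $y$ lies in the set of Theorem \ref{thm:CDY}.

Write $x = x' + x''$ as in Lemma \ref{lemma:weight}. Let $\alpha_1: H \to G$ be the surjection $G_1 \times S \to G$ on the first two factors, and $\alpha_2$ the inclusion of the last factor. Choose a torsion point $z \in H$ with $\alpha_1z = x'$ and $\alpha_2z = x''$, whose order $N$ is at most a constant times that of $x$. Call $a$ \emph{admissible} if it is a positive integer prime to $N$ to which Lemma \ref{lemma:weight} applies. For such $a$,
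\[ \sigma_ax = \varphi_a(z), \qquad \text{where } \varphi_a = a\alpha_1 + a^2\alpha_2. \]
Let $L$ be generated by the conjugates of $y$ and the $N$-torsion of our groups. Then
\[ \Lambda' := \Lambda + \log[L:K] = o(\Lambda^{3/2}). \]
We apply \S\ref{sect:negligible} to $z$, and put $B = \theta(H^*)$ and $b = \dim B$.

Let $\mu = (\Lambda'\Lambda^{1/2})^{1/2}$, and let $Q$ be a power of $2$ with $\log Q = \mu + O(1)$. Let $k = \lceil C\Lambda'/\mu\rceil$ for a large constant $C$. These choices ensure that
\begin{equation}\label{eq:params}
 \log Q = o(\Lambda), \qquad k^2 = o(\Lambda), \qquad \binom{Q}{k} > [L:K](4Q\Lambda)^b, \qquad Q^{(k-1)/2} > [L:K].
\end{equation}

\subsection{Independent conjugate covers}

For admissible $a$ put $\delta_a = \varphi_a^*\delta$. As $\pi$ is \'etale at $\sigma_ay$, the section $f$ has a formal branch at $\sigma_ax$ through this point. Let $f_a$ be its pullback under $\varphi_a$ to the formal neighbourhood of $z$ in $z + B$. It is defined over $L$.

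\begin{lemma}\label{lemma:samehull}
 The group $B' = \varphi_1(B)$ is nonzero, and $\varphi_a(B) = B'$ for admissible $a = N^{o(1)}$.
\end{lemma}

\begin{proof}
 The first claim holds because $0 \ne m_0x \in B'$. The forms on $G$ killing $\Lie B'$ have a basis of negligible height; let $\eta$ belong to it. We have $\varphi_a\theta(z^*) = m_0\sigma_ax = \varphi_1\theta(\sigma_az^*)$, and $\eta \circ \varphi_1\theta = 0$. By functoriality of $\xi_w$, the form $\theta^*\varphi_a^*\eta \in \omega_0$ therefore lies in $\cZ(z^*)$, and Theorem \ref{thm:isotropy} shows that it vanishes. So $\varphi_a(B) \subset B'$. The reverse inclusion follows in the same way from $\sigma_a^{-1}$.
\end{proof}

\begin{proposition}\label{prop:independent}
 There is a set $\cA$ of $Q$ admissible integers, all $N^{o(1)}$, such that the products $\prod_{a \in I}f_a$, for $I \subset \cA$, are linearly independent over the function field of $z + B$ (after choosing a rational trivialization of $\cL$).
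\end{proposition}

\begin{proof}
 We first find $\Delta = N^{o(1)}$ with the following property. If $\ell > \Delta$ is prime, and $\delta$ does not vanish identically on $g + B'$, then $\delta$ vanishes on at most a proportion $\Delta/\ell$ of $g + B'[\ell]$.

 The kernel of a small homomorphism has $N^{o(1)}$ components. So $\varphi_1\theta: H^* \to B'$ is surjective on $\ell$-torsion, and we may count on $H^*[\ell]$. The pullback of $\delta(g + \cdot)$ is a Laurent polynomial of degree $N^{o(1)}$ along the torus of $H^*$, whose coefficients are sections of line bundles of degree $N^{o(1)}$ on $A$. A nonzero coefficient vanishes on a proportion at most $N^{o(1)}/\ell^2$ of $A[\ell]$: intersect its divisor with the pullbacks under $[\ell]$ of $\dim A - 1$ general hyperplanes through $0$. Over the other points of $A[\ell]$, the Schwartz--Zippel lemma gives a proportion at most $N^{o(1)}/\ell$. This produces $\Delta$.

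 Now choose $Q$ primes $\ell > dQ\Delta$, not dividing $N$, one at a time, and let $a$ be the power of $\ell$ given by the exponent in Lemma \ref{lemma:weight}. We require that $\varphi_{a'}: B[\ell] \to B'[\ell]$ be surjective for each earlier choice $a'$. Each $a'$ excludes $O(\Lambda)$ primes, so we can keep $\ell = N^{o(1)}$. By induction, it suffices to show that $f_a$ is not in the field generated by the earlier $f_{a'}$.

 Let $Y_a$ be the normalized component of $\pi^{-1}(\sigma_ax + B')$ through $\sigma_ay$. It is ramified over $\sigma_ax + B'$, since otherwise it would be a semiabelian variety, contrary to Theorem \ref{thm:CDY}. Write $\varphi_a = \varphi' \circ [\ell]$. Every component of the pullback of $Y_a$ along $\varphi': \ell z + B \to \sigma_ax + B'$ is smooth and surjective over $Y_a$, and so is ramified. As $\ell > d$, it stays connected on pulling back by $[\ell]$. So the cover of $z + B$ defined by $f_a$ has a nonempty branch locus which is stable under $B[\ell]$.

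 The earlier $f_{a'}$ generate an extension unramified outside the zeros of the $\delta_{a'}$. These zeros cover a proportion at most $Q\Delta/\ell < 1$ of any coset of $B[\ell]$ in $z + B$, which finishes the proof.
\end{proof}

\subsection{Auxiliary sections}

The sections of $\cL^D$ over $H$ decompose under its torus as $\bigoplus_j H^0(A, \cL^D \otimes \mathcal{P}_j)$, where $j \in \ZZ^r$ runs over the characters and $\mathcal{P}_j \in \operatorname{Pic}^0(A)$. Let $\cS(D, D')$ be the part with $\|j\|_\infty \le D'$; we say its elements have \emph{bidegree} $(D, D')$. Fix a basis of $\cS(1,1)$.

\begin{lemma}\label{lemma:spanning}
 Let $T$ be large, $D \ge T$ and $16D'^2 \le DT$. Then $\cS(D, D')$ is spanned by products of $O(T + \log(D/T))$ sections $[2^i]^*X$, with $X$ in the fixed basis and $4^i \le D/T$.
\end{lemma}

\begin{proof}
 Let $g = \dim A$ and $4g < n \le 4g + 4$. For $\mathcal{P} \in \operatorname{Pic}^0(A)$, the sheaf $[2]_*(\cL^n \otimes \mathcal{P})$ is Castelnuovo--Mumford $0$-regular for every translate of $\cL$. Hence
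 \[ H^0(\cL^n \otimes \mathcal{P}_\epsilon) \otimes [2]^*H^0(\cL^{D_1} \otimes \mathcal{P}_j) \to H^0(\cL^{4D_1 + n} \otimes \mathcal{P}_{2j + \epsilon}) \]
 is surjective for all $D_1 \ge 1$ and all $j, \epsilon$. Use this $i$ times with $\epsilon \in \{0, 1\}^r$, where $i$ is maximal with $4^iT \le D$. We are left with a degree between $T - O(1)$ and $4T$, and a character of norm at most $T/2 + 1$. Whenever $\|j\|_\infty \le D_1$, the space $H^0(\cL^{D_1} \otimes \mathcal{P}_j)$ is spanned by products of $D_1$ elements of $\cS(1,1)$, because $\cL$ is a cube \cite[Proposition 7.3.4]{BL}.
\end{proof}

Assign to $f_a$ a bidegree $(d_a, d_a')$, with both entries $O(a^2)$, such that $\varphi_a^*b_n \in \cS(nd_a, nd_a')$ for all $n$. Put
\[ q' = d^2\sum_{a \in \cA}(d_a + d_a'), \qquad q = 320\,kQq'^2. \]
Both are $N^{o(1)}$. Choose $X_0 \in H^0(A, \cL)$ not vanishing at $z$. Multiplying $\prod_{a \in \cA}\delta_a$ by a positive power of $X_0$, we obtain $\hat\delta \in \cS(q, q')$, which does not vanish at $z$.

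\begin{definition}
 Let $V(n, m)$ be the $K$-span of the formal sections $\phi\prod_{a \in I}f_a^{e_a}$ of total bidegree $(mq, mq')$, where $\phi$ is a section over $H$, $I \subset \cA$, $\#I \le n$ and $0 \le e_a < d$. For a $K$-space $V$ of formal sections along $z + B$, let $r_T(V)$ be the $K$-dimension of its quotient by the sections vanishing to order at least $T$.
\end{definition}

The equations for the $f_a$ show that $V(n, m)V(n', m') \subset V(n + n', m + m')$. Multiplication by $X_0^q$ embeds $V(n, m)$ in $V(n, m + 1)$ and preserves orders of vanishing. For $\partial \in \Lie B$, the operator
\begin{equation}\label{eq:derivation}
 \Phi \mapsto \hat\delta\,X_0^{mq}\,\partial(\Phi/X_0^{mq})
\end{equation}
also maps $V(n, m)$ to $V(n, m + 1)$. Indeed, implicit differentiation of $f_a$ introduces only the denominator $X_0\delta_a$. The important point is that $n$ does not increase.

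\begin{proposition}\label{prop:growth}
 There are integers $T \ge \Lambda$ and $m \le 10kQT$, and a $K$-space $U$, with $r_{2T}(U) > \sqrt{2}\,r_T(U)$. The space $U$ is spanned by sections of $\cL^{mq}$ of the form
 \begin{equation}\label{eq:column}
  \phi\prod_{a \in I}\delta_a^{6T}f_a^{e_a}, \qquad \#I \le k^2, \quad 0 \le e_a < d,
 \end{equation}
 where $\phi$ is a product as in Lemma \ref{lemma:spanning}.
\end{proposition}

\begin{proof}
 By Proposition \ref{prop:independent}, $\dim V(k, 1) \ge \binom{Q}{k}$. All Taylor coefficients lie in $L$, so by \eqref{eq:params} some nonzero $\Phi \in V(k, 1)$ vanishes to order at least $2Q\Lambda$. Let $T_1$ be the largest power of $2$ not exceeding its order, and $T_0 = T_1/Q \ge \Lambda$. A suitable operator \eqref{eq:derivation} lowers a positive order by exactly one. So $V(k, 2T_1)$ contains elements of every order from $0$ to $T_1$.

 For $i \ge 1$ and $T \le T_1$ put $\rho_i(T) = r_T\left(V(ik, 10iT_1 - 6T)\right)$. Multiplying by elements of orders $0, T_0, \dots, (Q-1)T_0$ shows that
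 \[ \rho_{i+1}(T_1) \ge Q\rho_i(T_0). \]
 Suppose that $\rho_i(2T) \le \sqrt2\,\rho_i(T)$ for all $i \le k$ and all powers of two $T \in [T_0, T_1/2]$. Then $\rho_k(T_0) \ge Q^{(k-1)/2}\rho_1(T_0)$. But $\cS(1,1)$ defines an immersion of $H$, so
 \[ \rho_1(T_0) \ge \binom{T_0 + b - 1}{b}, \qquad\text{while}\qquad \rho_k(T_0) \le [L:K]\binom{T_0 + b - 1}{b}. \]
 This contradicts \eqref{eq:params}. Hence $\rho_i(2T) > \sqrt2\,\rho_i(T)$ for some such $i$ and $T$.

 Put $m = 10iT_1 - 6T$. Let $U$ be spanned by all sections \eqref{eq:column} of bidegree $(mq, mq')$ with $\#I \le ik$ and $\phi$ arbitrary. Then
 \[ \hat\delta^{6T}V(ik, m - 6T) \subset U \subset V(ik, m), \]
 so $r_{2T}(U) \ge \rho_i(2T)$ and $r_T(U) \le \rho_i(T)$. Each $\phi$ has bidegree $(D, D')$ with $D \ge mq/2$ and $D' \le mq'$. By the choice of $q$, Lemma \ref{lemma:spanning} applies.
\end{proof}

\subsection{Local estimates}

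Put $r = r_{2T}(U)$. Choose $r$ sections \eqref{eq:column} which are independent modulo order $2T$, and let $U'$ be their span. Give it the standard norms attached to this basis at all places of $K$. Let $U'_j$ be the subspace of sections of order at least $j$. For $\Phi \in U'_j$ let
\[ \Psi_j(\Phi) \in \Sym^j\omega_0 \otimes \cL^{mq}|_z \]
be the pullback under $\theta$ of the term of degree $j$ in $\Phi$.

\begin{proposition}\label{prop:local}
 There are numbers $C_v \ge 1$, with $\sum_v\log C_v = o(T\Lambda)$, such that
 \[ \|\Psi_j(\Phi)\|_w \le C_v\|\Phi\|_v \]
 for all $j < 2T$, all $\Phi \in U'_j \otimes K_v$ and all places $w \mid v$ of $L$.
\end{proposition}

\begin{proof}
 Count $\delta_a^{6T}f_a^{e_a}$ as $T$ factors. Then each section \eqref{eq:column} has at most $n_0 = O(k^2T + \log(mq/T)) = o(T\Lambda)$ factors. Let $\lambda = N^{o(1)}$ be a bound, at least $2$, for $m_0$ and for the norms of $\theta$, the $\varphi_a$ and the multipliers $2^i$.

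 \emph{Infinite places.} Near any point, trivialize $\cL$ by the holomorphic frame of norm $e^{-h(t)}$, where $t$ is the exponential coordinate and $h$ is the hermitian form attached to $\cL$. These frames are compatible with our pullbacks, up to constants of modulus $1$. Torsion points lie in a compact subgroup, so fixed sections are uniformly bounded on unit balls around them.

 Let $\varrho$ be the smaller of $1$ and the distance from $\sigma_ax$ to the zeros of $\delta$. On the ball of radius $\varrho$, the branch of $f$ is holomorphic and bounded, and $\delta = O(\varrho)$. By Cauchy's estimate, the terms of degree less than $2T$ in $\delta^{6T}f^{e_a}$ are at most $e^{O(T)}$ on the unit ball.

 Consider the sum of the suprema of the terms of degree less than $2T$, on a ball whose radius is a small multiple of $1/\lambda$. This seminorm is submultiplicative, so it is $e^{O(n_0)}$ on each section \eqref{eq:column}. We may thus take $\log C_v = O(n_0 + T\log\lambda + \log r)$. Here $\log r = O(\Lambda' + \log T) = o(T\Lambda)$.

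 \emph{Finite places.} Let $t \in \Lie H^*(\cO)$. By Lemma \ref{lemma:lifts}, $z^*$ has a lift $\tilde z^*$ of level $O(\nu)$ with tangent vector $E'(\varpi)(\xi_w(z^*) + ct)$. Put
 \[ \tilde z = z + m_0^{-1}\theta(\tilde z^* - z^*), \]
 a point of the formal neighbourhood of $z$ in $z + B$. If $\tilde z_0$ is any lift of $z$ of level $O(\nu)$, then $\tilde z = \tilde z_0 + m_0^{-1}(\theta\tilde z^* - m_0\tilde z_0)$, because $\theta z^* = m_0z$. So $\tilde z$, the $2^i\tilde z$ and the $\varphi_a\tilde z$ are all lifts of one level
 \[ J = O(\nu\log\lambda + \ord_\varpi m_0). \]

 We next evaluate $f_a$ on $\tilde z$, in the frame $\tau(\varphi_a\tilde z)$. After scaling by $u^{O(\nu)}$, it is a root of a monic polynomial $g$ over $R_J$. Its constant term lies in $\cO$, since $\sigma_ay$ is defined over $L$. Lift this constant term to $f_0 \in R_J$, and write $g(f_0) = z_Jg_0$ and $g'(f_0) = g_1$. Newton's method gives
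 \[ f_a = f_0 + g_1\sum_{i \ge 1}\gamma_i\,(z_Jg_0/g_1^2)^i, \qquad \gamma_i \in R_J. \]
 So $g_1^{4T}f_a^{e_a} \in R_J + s^{2T}F[[s]]$. The discriminant of $g$ lies in the ideal $(z_J, g_1)$, so its $6T$-th power lies in $(z_J^{2T}, g_1^{4T})$. Undoing the scaling, we find
 \[ \delta_a^{6T}f_a^{e_a} \in u^{-O(\nu T)}R_J + s^{2T}F[[s]]. \]

 Combine this with Lemma \ref{lemma:lifts}(3). The canonical norm of each frame at $s = 0$ is at most $|c|_w^{-O(1)}$. So there is an integer $n$, with $|\varpi^n|_w\,\|\tau(\tilde z)(0)\|_w^{mq} \le |c|_w^{-O(n_0)}$, such that all the sections \eqref{eq:column} take values in
 \[ \left(R_J + s^{2T}F[[s]]\right)u^n\tau(\tilde z)^{mq}. \]
 The same then holds for any $\Phi$ with $\|\Phi\|_v \le 1$, since $\cO_{K_v} \subset W$. If $\Phi$ has order at least $j$, the coefficient of $s^j$ in $\Phi(\tilde z)$ is
 \[ (E'(\varpi)/m_0)^j\,\Psi_j(\Phi)(\xi_w(z^*) + ct). \]
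 On applying (R1), the powers of $E'(\varpi)$ cancel, and we get
 \[ \|\Psi_j(\Phi)(\xi_w(z^*) + ct)\|_w \le |\varpi|_w^{-2JT}|c|_w^{-O(n_0)}. \]
 The residue field of $\cO$ is infinite and $\Psi_j(\Phi)$ is homogeneous. So the same bound holds on the whole ball generated by $\xi_w(z^*)$ and $c\Lie H^*(\cO)$. We may therefore take
 \[ C_v = |m_0|_v^{-O(T)}\,|c|_v^{-O(n_0 + T\log\lambda)}, \]
 and the sum of the logarithms is $o(T\Lambda)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Give $U'_j/U'_{j+1}$ the quotient norms, and let $n_j$ be its dimension. The map $\Psi_j$ is injective on this quotient, and $z$ has height zero for $\cL$. By Corollary \ref{cor:forms} and Proposition \ref{prop:local}, every nonzero vector in the quotient has height at least $j\kappa\Lambda - o(T\Lambda)$. Minkowski's first theorem over $K$ then bounds its normalized arithmetic degree by
\[ n_j\left(-j\kappa\Lambda + o(T\Lambda) + O(\log 2r)\right). \]
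These degrees add up to the degree of $U'$, which is zero. Hence $\sum_j jn_j = o(rT)$. On the other hand, Proposition \ref{prop:growth} gives
\[ \sum_j jn_j \ge T\left(r - r_T(U)\right) \ge (1 - 2^{-1/2})\,rT. \]
This contradiction proves the theorem. \qed

\begin{remark}
 The hypothesis on the stabilizer is needed. If $Y$ is pulled back from a proper quotient of $G$, the order of $x$ can be arbitrarily large compared with that of its image. The exponent $3/2$ comes from \eqref{eq:params}, and we do not claim that it is optimal. The proof does not give an explicit constant or exceptional set.
\end{remark}

\section{Hilbert irreducibility at torsion points}\label{sect:hilbert}

In this section we may enlarge $K$, and replace $X$ by its disjoint union with another variety, since this only enlarges $\mathbb{K} = K_X\Kab$. In particular we assume that $\mathbb{K}$ contains the torsion of $G$. By the Manin--Mumford theorem for semiabelian varieties \cite{Hin}, it suffices to prove that the exceptional torsion points are not Zariski dense.

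\subsection{Proof of Theorem \ref{thm:B}}

We use induction on $\dim G$. Let $G_0$ be the identity component of the stabilizer of the branch locus. As this locus is a nonempty divisor, $G_0 \ne G$.

Suppose first that $G_0 = 0$. Choose the lattices defining $\rho$ to include the duals of the $T_\ell G$, and make the $\rho_\ell$ independent by Theorem \ref{thm:serre}. If $y \in Y(\mathbb{K})$ lies over a point of order $N$, then $[K_N(y) : K_N] \le d$. By Proposition \ref{prop:closure}, the Galois closure of $K(y)$ has degree $O(N^{n^2})$. So Theorem \ref{thm:A} shows that either $\pi(y) \in Z$ or $N$ is bounded.

Now suppose $G_0 \ne 0$. Pull $Y$ back under multiplication by $d!$. Every component of the result is ramified over $G$, and points of $Y(\mathbb{K})$ over torsion points lift to $\mathbb{K}$-points of these components over torsion points. Let $G^\circ$ be the complement of the new branch locus. Loops in a coset of $G_0$ map to $d!$-th powers of loops, so they have trivial monodromy. By the exact sequence
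\[ \pi_1(G_0) \to \pi_1(G^\circ) \to \pi_1(G^\circ/G_0) \to 1, \]
each component is the pullback of a ramified cover of $G/G_0$. After enlarging $K$, the induction hypothesis applies to these covers. \qed

\subsection{Proof of Theorem \ref{thm:C}}

We may assume that the geometric Galois closure $\tilde Y \to G$, and the action of its group $\mathcal{G}$, are defined over $K$. Let $\mathcal{G}^0$ be the normal subgroup generated by the inertia groups. Its orbits on the generic fibre of $Y$ define an \'etale subcover, so $\mathcal{G}^0$ acts transitively on that fibre.

Let $x$ be a torsion point outside the branch locus, and $\mathcal{D} \subset \mathcal{G}$ a decomposition group at $x$ over $\mathbb{K}$. Then $x$ lifts to a $\mathbb{K}$-point of $\tilde Y/\mathcal{D}$. If $\mathcal{D}$ does not contain $\mathcal{G}^0$, this cover is ramified. Applying Theorem \ref{thm:B} to these finitely many covers, we see that $\mathcal{D} \supset \mathcal{G}^0$ for all $x$ outside a proper closed subset. For such $x$ the fibre $\pi^{-1}(x)$ is irreducible over $\mathbb{K}$. \qed

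\begin{thebibliography}{99}

\bibitem{BFP} L.~Bary-Soroker, A.~Fehm and S.~Petersen, \emph{Ramified covers of abelian varieties over torsion fields}, arXiv:2206.01582.

\bibitem{Ber} D.~Bertrand, \emph{Galois descent in Galois theories}, arXiv:1007.3047.

\bibitem{BL} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225; see also Part (I), arXiv:2511.04405.

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem{Chi} W.~Chi, \emph{$\ell$-adic and $\lambda$-adic representations associated to abelian varieties defined over number fields}, Amer. J. Math. \textbf{114} (1992), 315--353.

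\bibitem{Col} P.~Colmez, \emph{P\'eriodes $p$-adiques des vari\'et\'es ab\'eliennes}, Math. Ann. \textbf{292} (1992), 629--644.

\bibitem{CDJLZ} P.~Corvaja, J.~L.~Demeio, A.~Javanpeykar, D.~Lombardo and U.~Zannier, \emph{On the distribution of rational points on ramified covers of abelian varieties}, Compos. Math. \textbf{158} (2022), 2109--2155.

\bibitem{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007), 527--554.

\bibitem{FW} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, 3rd ed., Vieweg, 1992.

\bibitem{Fon} J.-M.~Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. \textbf{65} (1982), 379--409.

\bibitem{Hin} M.~Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. \textbf{94} (1988), 575--603.

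\bibitem{Kaw} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981), 253--276.

\bibitem{Rib} K.~Ribet, \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. \textbf{46} (1979), 745--761.

\bibitem{RT} D.~Roy and J.~L.~Thunder, \emph{An absolute Siegel's lemma}, J. Reine Angew. Math. \textbf{476} (1996), 1--26.

\bibitem{Ser} J.-P.~Serre, \emph{Un crit\`ere d'ind\'ependance pour une famille de repr\'esentations $\ell$-adiques}, Comment. Math. Helv. \textbf{88} (2013), 541--554.

\bibitem{Win} J.-P.~Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. Reine Angew. Math. \textbf{553} (2002), 1--16.

\bibitem{Zan} U.~Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. \textbf{153} (2010), 397--425.

\bibitem{Zar} Yu.~G.~Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. \textbf{79} (1985), 309--321.

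\bibitem{Zyw} D.~Zywina, \emph{An effective open image theorem for abelian varieties}, arXiv:1910.14171.

\end{thebibliography}

\end{document}
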